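\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\title{Existence of Hessian metrics on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed manifold carries a Hessian metric if and only if its real Pontryagin classes vanish. Thus the topological obstruction found by Amari and Armstrong is the only one. When it vanishes, we prove that every Riemannian metric on the manifold is a uniform limit of Hessian metrics.
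\end{abstract}

\section{Introduction}

A smooth Riemannian metric $g$ is \emph{Hessian} if each point lies in a chart in which $g_{ij}=\partial_i\partial_j\phi$ for some function $\phi$. Our purpose is to decide which closed manifolds carry a metric of this kind.

Hessian metrics are the natural metrics of convex duality. They underlie interior point methods \cite{NN}, and in information geometry they appear as the metrics that locally belong to a dually flat structure \cite{AN,Shima}. Amari and Armstrong \cite{AA} took up the question, raised in \cite{AN}, of which Riemannian manifolds are locally dually flat. In dimension $2$ all of them are. This is proved in \cite{AA} for analytic metrics, and by Han and Wang \cite{HW} and Bryant \cite{Bryant} for smooth ones. In higher dimensions the equations are overdetermined and a generic metric is not Hessian. Moreover, the Pontryagin forms of a Hessian metric are identically zero \cite[Theorem 3]{AA}, so a manifold such as $\C P^2$ has no Hessian metric at all.

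On the positive side, \cite{AA} offers surfaces, hyperbolic manifolds and their products. The gap between these examples and the obstruction suggests two global forms of the original question.

\begin{problem}
Which closed manifolds carry a Hessian metric?
\end{problem}

\begin{problem}
Which Riemannian metrics on a closed manifold can be uniformly approximated by Hessian metrics?
\end{problem}

We solve both problems in all dimensions.

\begin{theorem}\label{thm:main}
For a closed smooth manifold $M$ the following are equivalent.
\begin{enumerate}[(i)]
\item The Pontryagin classes of $M$ vanish in $H^*(M;\R)$.
\item $M$ carries a Hessian metric.
\item Every Riemannian metric on $M$ is a uniform limit of Hessian metrics.
\end{enumerate}
\end{theorem}

The implication (ii)$\Rightarrow$(i) is the theorem of Amari and Armstrong, and (iii)$\Rightarrow$(ii) is trivial. In dimensions $\geq4$ one cannot ask for $C^2$ convergence in (iii), since the Pontryagin forms would pass to the limit. The signature theorem and Novikov's theorem on the topological invariance of rational Pontryagin classes \cite{Novikov} give the following consequences.

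\begin{corollary}
Hessian metrics exist, and are uniformly dense, on every closed $3$-manifold, every homotopy sphere and every compact Lie group. A closed connected $4$-manifold has a Hessian metric if and only if it is non-orientable or has signature zero. If two closed smooth manifolds are homeomorphic and one has a Hessian metric, then so does the other.
\end{corollary}

As in \cite{AA}, the flat connection belonging to a Hessian metric is only required to exist locally. Asking for a global one is a different and much more restrictive problem. For example, it forces the fundamental group to be infinite \cite{AT}; see \cite{Gnandi,Liu} for recent results.

The proof of (i)$\Rightarrow$(ii) has three steps. First we give $M\times\R^k$ a flat structure with cone singularities and distinguished coordinate axes. Next we recover $M$ as an intersection of $k$ hypersurfaces, each the boundary of a union of coordinate boxes. Finally we round the corners of these hypersurfaces while changing the ambient metric, so that it is Hessian and splits as a product along each of them. Their intersection then inherits a Hessian metric.

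Several ingredients are borrowed. The first step rests on the splitting theorem of Segal and Becker \cite{Segal73,Becker} and on Haefliger's classifying spaces \cite{Haefliger}. The use of the plus construction to make bundles flat follows Hausmann and Vogel \cite{HV} and Freedman \cite{Freedman}. Cone structures like ours occur in dimension $3$ in \cite{CT}. The second step is related to the cubical approximation of submanifolds of Euclidean space \cite{Funar,BHV} and to the generic unions of boxes of \cite{Richter}. The proof of (iii) adapts the corrugations of Nash and Kuiper \cite{Nash,Kuiper}.

The three steps occupy Sections \ref{sec:cubical}, \ref{sec:boxes} and \ref{sec:corners}. Section \ref{sec:dense} proves (ii)$\Rightarrow$(iii). Throughout, $M$ is closed, connected and of dimension $n$. We use freely that products of Hessian metrics are Hessian.

\section{A cubical structure on $M\times\R^k$}\label{sec:cubical}

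For an integer $q\geq3$, let $Q_q$ denote $\C$ with the singular metric $|d(z^{q/4})|^2$. This is the cone formed by $q$ Euclidean quadrants. Away from the vertex, the real and imaginary parts of a branch of $z^{q/4}$ are Euclidean coordinates, determined up to sign and order. A \emph{model} is a product
\[ Q_{q_1}\times\dots\times Q_{q_s}\times\R^m,\qquad q_i\neq4, \]
with the smooth structure of $\C^s\times\R^m$. Its \emph{axes} are the coordinate directions just described, together with those of $\R^m$. An \emph{automorphism} is an isometry between open subsets of models which takes axes to axes.

Any point of a model has a neighbourhood isomorphic to a neighbourhood of the origin in some model, because a cone contributes a factor $\R^2$ away from its vertex. An automorphism taking origin to origin preserves the singular set. Near the origin it therefore permutes the cone factors, acts on each $Q_q$ by an element of the dihedral group $D_q\subset O(2)$ of order $2q$, and acts on $\R^m$ by a signed permutation. In particular, automorphisms are smooth.

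A \emph{cubical structure} on a smooth manifold is a smooth atlas, with values in models, whose transition maps are automorphisms. Each point has a \emph{centred chart} taking it to the origin. We write $x_1,\dots,x_m$ for the coordinates on the factor $\R^m$ of such a chart.

\begin{theorem}\label{thm:cubical}
If the real Pontryagin classes of $M$ vanish, then $M\times\R^k$ has a cubical structure for some $k\geq1$.
\end{theorem}

We begin with a lemma in $K$-theory. For $m,q\geq5$, consider the wreath product $G=\Sigma_m\wr D_q\subset O(2m)$. It contains the alternating group $A_5\subset\Sigma_m$. Put
\[ BG^+=BG\cup_{BA_5}BA_5^+, \]
where $BA_5^+$ is Quillen's plus construction. The inclusion $BG\to BG^+$ is a homology isomorphism. So there is a unique class $\rho\in KO(BG^+)$ whose restriction to $BG$ is the standard representation minus the trivial bundle of rank $2m$. Here $KO$ means representable $K$-theory.

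\begin{lemma}\label{lem:K}
Every torsion element $\xi\in KO(M)$ is the pullback of $\rho$ under a map $M\to BG^+$, for some $m$ and $q$.
\end{lemma}

\begin{proof}
Let $H$ be a subgroup of $O(2)$. The space $\coprod_m B(\Sigma_m\wr H)$ comes from a symmetric monoidal category, and the associated spectrum $E_H$ is the suspension spectrum $\Sigma^\infty BH_+$, naturally in $H$ \cite[\S3]{Segal74}. The standard representations give a map of spectra $\lambda_H:E_H\to ko$ whose restriction to $B(\Sigma_m\wr H)$ classifies $\R^{2m}$. Write $\lambda$ for $\lambda_{O(2)}$.

We first recall Becker's argument \cite{Becker} that each vector bundle $V$ of rank $2m$ over a finite complex $Y$ lies in the image of $\lambda$. Let $\pi:P\to Y$ be the associated bundle with fibre $O(2m)/(\Sigma_m\wr O(2))$. The structure group of $\pi^*V$ reduces to $\Sigma_m\wr O(2)$, so $\pi^*V$ is in the image of $\lambda$. The fibre has Euler characteristic $1$, being the quotient by the normalizer of a maximal torus. The transfer \cite{BG} is therefore a stable map $Y_+\to P_+$ whose composite with $\pi$ is the identity on homology. Hence $\pi$ has a stable section. Pulling back along this section shows that $V$ is in the image of $\lambda$.

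Taking $Y$ to be a sphere, we see that $\lambda$ is rationally onto on homotopy groups. Both $H_d(BO(2);\Q)$ and $\pi_d(ko)\otimes\Q$ have dimension $1$ if $4$ divides $d\geq0$, and vanish otherwise. So $\lambda$ is a rational equivalence. Since $\xi$ has rank $0$, we can write $\xi=\lambda(\eta)$ with $\eta\in E_{O(2)}^0(M)$, and $\eta$ must be torsion.

Now let $D$ be the union of the $D_q$, with the discrete topology. The homotopy fibre of $BD\to BO(2)$ is a $K(\Q,1)$, so this map is an isomorphism on mod $p$ homology for every prime $p$. The cofibre of $E_D\to E_{O(2)}$ is thus a rational spectrum, and the torsion class $\eta$ maps to zero in it. So $\eta$ lifts to $E_D^0(M)$. As $\xi$ has rank $0$, the lift is a map from $M$ to the identity component of $\Omega^\infty E_D$.

By the group completion theorem \cite{Segal74,MS}, this component is the plus construction of $B(\Sigma_\infty\wr D)$ with respect to the commutator subgroup. That subgroup is the normal closure of $A_5$. Indeed $A_5$ is perfect, and killing it kills all even permutations and so identifies the commuting copies of $D$, leaving an abelian group. The component is therefore equivalent to the directed union of the complexes $BG^+$, on each of which $\lambda_D$ restricts to $\rho$. The compact space $M$ maps into one of them.
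\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubical}]
The Pontryagin character is a rational isomorphism, so $TM-n$ is torsion in $KO(M)$. Choose $G$ and a map $M\to BG^+$ as in Lemma \ref{lem:K}, and put $N=2m$.

Let $T$ be the disjoint union of the models of dimension $N$, and let $\Gamma$ be the \'etale groupoid of germs of automorphisms of $T$. A $\Gamma$-structure on a space is given by an open cover $\{U_\alpha\}$, continuous maps $f_\alpha:U_\alpha\to T$, and a continuous cocycle $\gamma_{\alpha\beta}:U_\alpha\cap U_\beta\to\Gamma$ in which $\gamma_{\alpha\beta}(y)$ is a germ taking $f_\beta(y)$ to $f_\alpha(y)$. Haefliger \cite{Haefliger} constructs a space $B\Gamma$ with a universal $\Gamma$-structure. The derivatives of the germs define a vector bundle $\nu$ of rank $N$ over $B\Gamma$.

The group $G$ acts on the model $(Q_q)^m$ by automorphisms fixing the origin. This gives a map $BG\to B\Gamma$ under which $\nu$ pulls back to the standard representation. We claim that $A_5$ maps trivially to $\pi_1(B\Gamma)$.

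A path in $T$, with a germ joining its ends, defines a loop in $B\Gamma$. Its free homotopy class is unchanged by deforming these data or by developing the path into another model. Now a circle about the vertex of $Q_3\times\R^{N-2}$ is contractible. It develops to an arc in $\R^N$ whose ends are joined by a quarter turn of a coordinate plane. Shrinking the arc to the origin shows that quarter turns, regarded as elements of the isotropy group of $0\in\R^N$, map trivially to $\pi_1(B\Gamma)$. Quarter turns generate all signed permutations of determinant $1$. Finally, an element of $A_5$ fixes the diagonal of $(Q_q)^m$ pointwise. So its loop can be moved to a non-singular point of the diagonal, where it acts by a permutation matrix of determinant $1$. This proves the claim.

It follows that $BG\to B\Gamma$ extends over $BG^+$. The pullback of $\nu-N$ to $BG^+$ is $\rho$, since the two agree on $BG$. We obtain a $\Gamma$-structure on $M$ whose bundle $\nu$ is stably equivalent to $TM$.

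Pull this structure back to an open tubular neighbourhood $U$ of $M$ in some $\R^l$, and form its graph \cite{Haefliger}. This is the manifold $X$ obtained by gluing small neighbourhoods of the graphs of the $f_\alpha$ in $U_\alpha\times T$ by the maps $(y,t)\mapsto(y,\gamma_{\alpha\beta}(y)t)$. Locally $\gamma_{\alpha\beta}(y)$ is represented by a single automorphism, so the gluing maps are automorphisms of $\R^l\times T$. Thus $X$ is cubical. The $f_\alpha$ define a continuous map $M\to X$ under which $TX$ pulls back to $\R^l\oplus\nu$.

Make this map smooth, and take its product with an embedding $M\to\R^{l'}$. We get an embedding of $M$ in the cubical manifold $X\times\R^{l'}$. Its normal bundle is stably trivial, hence trivial if $l'$ is large. A tubular neighbourhood is the required $M\times\R^k$.
\end{proof}

\section{Cutting out $M$ with boxes}\label{sec:boxes}

Let $X$ be a cubical manifold. Write $S_q(r)\subset Q_q$ for the right-angled polygon formed by the $q$ squares of side $r$ at the vertex. A \emph{box} is a subset of a chart which is a product of such polygons and of compact intervals. Its \emph{faces} are obtained by replacing one polygon by a side, or one interval by an endpoint.

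Near each face $F_a$ let $t_a$ be the normal coordinate which vanishes on $F_a$ and increases outwards. In a centred chart at a point of $F_a$ we have $t_a=\pm x_i$ for some $i$. A finite family of boxes is in \emph{general position} if, at every point, the faces through that point are normal to distinct axes. For a finite family $\B$, let $\partial\B$ be the set of points which lie in some box of $\B$ but in the interior of none.

We measure distances with a fixed complete smooth metric on $X$. A \emph{$\delta$-rounding} of $\B$ is a compact domain $\Omega$ with smooth boundary such that:
\begin{enumerate}[(R1)]
\item $\Omega$ lies within $\delta$ of the union of the boxes, and contains each point of a box that is further than $\delta$ from the boundary of that box;
\item at each $x\in\partial\Omega$, the outward conormal is a non-negative combination of the covectors $dt_a(x)$, where $F_a$ runs over the faces of $\B$ within $\delta$ of $x$.
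\end{enumerate}
For small $\delta$, condition (R1) puts $\partial\Omega$ in any given neighbourhood of $\partial\B$. Also, if several families are together in general position, then (R2) and compactness show that the boundaries of their $\delta$-roundings are mutually transverse for small $\delta$.

\begin{theorem}\label{thm:boxes}
Suppose that $X=M\times\R^k$ is cubical. There are finite families of boxes $\B_1,\dots,\B_k$, together in general position, and a $\delta>0$ with the following property. If $\Omega_j$ is any $\delta$-rounding of $\B_j$ and $H_j=\partial\Omega_j$, then $M$ is diffeomorphic to a component of $H_1\cap\dots\cap H_k$.
\end{theorem}

\begin{proof}
Put $N_0=M\times\R^k$ and $N_j=M\times S^{k-j}$ for $1\leq j\leq k$. Let $\eta_0(p,y)=|y|^2-1$, and for $1\leq j<k$ let $\eta_j$ be a linear coordinate on the sphere. For small $|c|$ we identify $\eta_j^{-1}(c)$ with $N_{j+1}$.

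By induction we construct families $\B_1,\dots,\B_j$, an open and closed subset $P_j$ of $\partial\B_1\cap\dots\cap\partial\B_j$, and a smooth map $\pi_j$ from a neighbourhood of $P_j$ to $N_j$, such that the following holds.
\begin{quote}
$(*)$ Given a neighbourhood of $P_j$, for small enough $\delta$ and any $\delta$-roundings, there is a union $\wt P_j$ of components of $H_1\cap\dots\cap H_j$ which lies in that neighbourhood and is mapped diffeomorphically onto $N_j$ by $\pi_j$.
\end{quote}
We start with $P_0=\wt P_0=X$ and $\pi_0=\id$. Since $N_k$ consists of two copies of $M$, the case $j=k$ proves the theorem. Suppose that $(*)$ holds for some $j<k$, and call the faces chosen so far \emph{old}.

\smallskip
\emph{A vector field.} Consider the points which lie on exactly a given set of old faces and have a given number of cone factors in their centred charts. They form a submanifold. Its tangent space is spanned by the \emph{free} axes, meaning the $\partial/\partial x_i$ which are not normal to an old face through the point. By Sard's theorem, choose a small $c$ which is a regular value of $\eta_j\circ\pi_j$ on all these submanifolds. Put
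\[ f=\eta_j\circ\pi_j-c,\qquad C=P_j\cap\{f=0\}. \]
The set $C$ is compact. At each $p\in C$ there is a free axis $v_p=\pm\partial/\partial x_i$ with $df(v_p)>0$. Take a centred chart at $p$ so small that this inequality holds throughout, and that it meets only those old faces which contain $p$. Patch finitely many of the $v_p$ with non-negative cutoff functions supported in these charts. We get a smooth compactly supported vector field $v$ with two properties.
\begin{enumerate}[(V1)]
\item $df(v)>0$ on $C$, and $dt_a(v)=0$ near every old face $F_a$.
\item In a centred chart at any $y\in C$ we have $v=\sum v^i\,\partial/\partial x_i$ near $y$, with no component along the cones. For each $i$, either $v^i$ vanishes near $y$, or else $\partial_if(y)\neq0$ and $v^i\partial_if\geq0$ near $y$.
\end{enumerate}
For (V2), note that if $y$ is in the support of the cutoff for $p$, then $v_p$ is one of the fields $\pm\partial/\partial x_i$ of the chart at $y$. Fix $e>0$ so small that $df(v)>0$ on the compact set $\Lambda=P_j\cap\{0\leq f\leq e\}$.

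\smallskip
\emph{The new boxes.} Let $y\in C$. Call $i$ \emph{active} if $v^i$ does not vanish identically near $y$. Reversing coordinates, we may suppose that $\partial_if>0$ and $v^i\geq0$ near $y$ for all active $i$. Choose $0<\eps\ll r\ll1$. Form the box whose factors are $[-r,\eps]$ for active $i$, $[-\eps,\eps]$ for the other $i$, and $S_q(\eps)$ for each cone.

If $i$ is active, the face $x_i=-r$ lies in $\{f<0\}$. This is clear for $\eps=0$, because $f(y)=0$ and $f$ increases in each active coordinate, and it persists for small $\eps$. On every other face $dt_a(v)\geq0$ by (V2). We may also suppose that the box lies in $\{f<e\}$.

Finitely many of these boxes cover $C$ with their interiors. All the properties just listed survive small changes in the endpoints of the intervals and the sizes of the polygons. Adjust these parameters one box at a time. Only finitely many values of each must be avoided to put the new and old boxes together in general position. Let $\B_{j+1}$ be the resulting family. Each new face $F_a$ either lies in $\{f<0\}$ or satisfies $dt_a(v)\geq0$ everywhere.

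By general position, there is a compactly supported vector field $w$ with $dt_a(w)>0$ on every new face and $dt_a(w)=0$ near every old face. Near a given point one can take the sum of the outward normals of the new faces through it, and these choices can be patched. Let $u$ be $v$ plus a small positive multiple of $w$. Then $df(u)>0$ on $\Lambda$, we have $dt_a(u)=0$ near old faces, and $dt_a(u)>0$ on each new face that is not contained in $\{f<0\}$.

\smallskip
\emph{The inductive step.} Put $P_{j+1}=P_j\cap\partial\B_{j+1}\cap\{f>0\}$. This is open and closed in $P_j\cap\partial\B_{j+1}$, since $C$ misses $\partial\B_{j+1}$. The flow of $u$ preserves each old box and its interior, so it preserves $P_j$. Hence the backward orbit of a point of $P_{j+1}$ stays in $\Lambda$ until it reaches $\{f=0\}$, which it meets transversally. This defines a smooth map $\kappa$ from a neighbourhood of $P_{j+1}$ to $\{f=0\}$. Put $\pi_{j+1}=\pi_j\circ\kappa$, with values in $\eta_j^{-1}(c)=N_{j+1}$.

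Now take $\delta$ small, so that $\wt P_j$ lies close to $P_j$. By (R2), $u$ is tangent to $\wt P_j$. The compact set $\wt P_j\cap\{0\leq f\leq e\}$ lies close to $\Lambda$, so it is swept out by orbit segments running from $f=0$ to $f=e$. By (R1), each segment begins in the interior of $\Omega_{j+1}$ and ends outside $\Omega_{j+1}$. By (R2), it can only cross $H_{j+1}$ transversally and outwards. So it crosses exactly once.

Thus $\kappa$ maps $\wt P_{j+1}=\wt P_j\cap H_{j+1}\cap\{f>0\}$ diffeomorphically onto $\wt P_j\cap\{f=0\}$, which $\pi_j$ maps diffeomorphically onto $N_{j+1}$. The set $\wt P_{j+1}$ is a union of components of $\wt P_j\cap H_{j+1}$, and by compactness it lies as close as we please to $P_{j+1}$. This is $(*)$ for $j+1$.
\end{proof}

\section{Rounding corners with Hessian metrics}\label{sec:corners}

A corner is a two dimensional object. We will change the metric of the plane so that a rounded corner becomes a straight line in a flat strip. Because the change is made by altering a potential, it can be cut off in the other directions without leaving the class of Hessian metrics.

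Fix a convex set $L\subset\R^2$ with smooth boundary, obtained from the quadrant $\{x_1\leq0,\ x_2\leq0\}$ by rounding its corner within distance $\frac12$ of the origin. Let $\tau$ be a smooth function which equals the signed distance from $\partial L$ near $\partial L$. We take it to be negative in the interior of $L$, positive outside $L$, and bounded away from zero at distance $\geq1$ from $\partial L$. Near $\partial L$, the form $d\tau$ is a non-negative combination of $dx_1$ and $dx_2$. Near the two straight ends, $\tau$ equals $x_1$ or $x_2$.

\begin{lemma}\label{lem:plane}
There are a function $\psi\in C_c^\infty(\R^2)$ and a compactly supported isotopy $\Phi_s$ of $\R^2$, with $\Phi_0=\id$, such that $I+\Hess\psi$ is positive definite and the metric $h=\Phi_1^*(I+\Hess\psi)$ has the form $d\tau^2+d\sigma^2$ near $\partial L$, for some function $\sigma$.
\end{lemma}

\begin{proof}
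Use polar coordinates $(r,\theta)$ centred at $(-1,-1)$, with $\theta=0$ in the direction $(0,-1)$. Then $\partial L$ meets each ray with $0<\theta<3\pi/2$ once. Let $p(\theta)$ be a positive periodic function with $p+p''>0$, and put $F=rp(\theta)$. Since $\Hess F=r(p+p'')\,d\theta^2$, we have
\begin{equation}\label{eq:cone}
\Hess\bigl(\tfrac12F^2\bigr)=dF^2+F^2d\vartheta^2,\qquad \vartheta=\int_0^\theta\sqrt{1+p''/p}\;d\theta.
\end{equation}
This metric is flat. (In Finsler geometry $\vartheta$ is known as the Landsberg angle.)

We can choose $p$ with $p-1$ compactly supported in $(0,3\pi/2)$ and $\vartheta(3\pi/2)=\pi$. To see this, take a periodic function $\omega$ such that $1+\omega''$ is positive and $\sqrt{1+\omega''}$ has mean less than $\frac12$. Take a cutoff $0\leq\chi\leq1$ supported in $(0,3\pi/2)$, equal to $1$ there except on a set of measure $\frac12$. For $p=1+j^{-2}\chi(\theta)\omega(j\theta)$ we have $p\to1$ and $p''-\chi\omega''(j\theta)\to0$ uniformly as $j\to\infty$. So for large $j$ we have $p+p''>0$ and $\vartheta(3\pi/2)<\pi$. Linear interpolation between this $p$ and the constant $1$ gives the value $\pi$ exactly.

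On the sector $0<\theta<3\pi/2$, the functions $\tau'=F\sin\vartheta-1$ and $F\cos\vartheta$ are Euclidean coordinates for \eqref{eq:cone}. The curve $\tau'=0$ meets each ray once. We have $\tau'=x_1$ for $\theta$ near $0$, and $\tau'=x_2$ for $\theta$ near $3\pi/2$. Both $\tau$ and $\tau'$ increase along rays near their zero sets. So there is a compactly supported diffeomorphism $\Phi_1$, preserving each ray, with $\tau'\circ\Phi_1=\tau$ near $\partial L$. Linear interpolation along the rays gives $\Phi_s$.

Finally, let $\beta$ be a compactly supported function with values in $[0,1]$, equal to $1$ on $[-1,1]$, and put
\[ \psi=\tfrac12\,\beta\bigl(A^{-1}\log r\bigr)\,(F^2-r^2). \]
By homogeneity, $I+\Hess\psi=(1-\beta)I+\beta\Hess(\frac12F^2)+O(1/A)$ uniformly. This is positive definite for large $A$. The part of the curve $\tau'=0$ on which $\theta\in\supp(p-1)$ is compact. So for large $A$ the metric $I+\Hess\psi$ agrees with \eqref{eq:cone} near the whole curve.
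\end{proof}

We rescale by putting $\psi_\eps(x)=\eps^2\psi(x/\eps)$, $\Phi^\eps_s(x)=\eps\Phi_s(x/\eps)$ and $\tau_\eps(x)=\eps\tau(x/\eps)$. Let $h_\eps$ be the corresponding metric.

\begin{lemma}\label{lem:cutoff}
Given $j\geq0$ and $\delta>0$, for all small $\eps$ there is a Hessian metric $\hat h$ on $\R^2\times\R^j$, with coordinates $(x,w)$, such that:
\begin{enumerate}[(a)]
\item $\hat h=|dx|^2+|dw|^2$ outside the set $\{|x|\leq\delta,\ w_i\leq2\delta\text{ for all }i\}$;
\item for any set of indices $J$, on the region where $w_i<\delta$ for all $i\in J$, $\hat h$ is the product of $\sum_{i\in J}dw_i^2$ and a Hessian metric in the other variables;
\item $\hat h=h_\eps+|dw|^2$ where all $w_i<\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(w)=\prod_i\chi_0(w_i)$, where $0\leq\chi_0\leq1$, $\chi_0=1$ on $(-\infty,\delta]$ and $\chi_0=0$ on $[2\delta,\infty)$. The Hessian of
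\[ \tfrac12|x|^2+\tfrac12|w|^2+\chi(w)\psi_\eps(x) \]
is $(I+\chi\Hess\psi_\eps)\oplus I+O(\eps)$, which is positive definite for small $\eps$. Let $\hat h$ be its pullback under the diffeomorphism $(x,w)\mapsto(\Phi^\eps_{\chi(w)}(x),w)$. All three properties can be read off from these formulae.
\end{proof}

We now apply this model globally. By a \emph{cornered domain} in a manifold $X$ we mean a set $R=\{t_1\leq0,\dots,t_m\leq0\}$, where the $t_a$ are smooth functions on $X$ that are bounded away from zero outside a compact set. Its faces are the compact sets $F_a=R\cap\{t_a=0\}$. A box is a cornered domain: extend each $t_a$ from a neighbourhood of its face so that it is negative on the rest of the box, and equal to $1$ outside a small neighbourhood of the box.

A metric $g$ is \emph{adapted} to a finite family of cornered domains if each point $x\in X$ has a neighbourhood on which
\begin{equation}\label{eq:adapted}
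g=\sum_{F_a\ni x}dt_a^2+g'.
\end{equation}
The sum is over the faces of all the domains. The formula means that the neighbourhood is a Riemannian product of a Euclidean open set, with coordinates $t_a$, and a manifold with a \emph{Hessian} metric $g'$.

\begin{proposition}\label{prop:merge}
Suppose that some metric $g$ is adapted to a family containing $R=\{t_1\leq0,\dots,t_m\leq0\}$, where $m\geq2$. Put
\[ t'=\tau_\eps(t_1,t_2),\qquad R'=\{t'\leq0,\ t_3\leq0,\dots,t_m\leq0\}. \]
For small $\eps$, some metric is adapted to the family obtained by replacing $R$ with $R'$.
\end{proposition}

\begin{proof}
Let $Z=F_1\cap F_2$. Cover $Z$ by finitely many neighbourhoods $V$, of points $z\in Z$, on which \eqref{eq:adapted} holds for $x=z$. Choose each $V$ so small that it meets only faces containing $z$, and that $t_i<0$ on $V$ whenever the face $F_i$ of $R$ does not contain $z$. The compact sets
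\[ Z_\delta=\{t_1^2+t_2^2\leq\delta^2,\ t_3\leq2\delta,\dots,t_m\leq2\delta\} \]
shrink to $Z$ as $\delta\to0$. Fix $\delta$ so that the $V$ cover $Z_\delta$. Take $\eps\ll\delta$ and $\hat h$ as in Lemma \ref{lem:cutoff}, with $j=m-2$, and define
\[ \hat g=g+(t_1,\dots,t_m)^*\bigl(\hat h-|dx|^2-|dw|^2\bigr). \]

Outside $Z_\delta$ the metric is unchanged, by (a). There $t'$ agrees with $t_1$ or $t_2$ near the new face $F'=R'\cap\{t'=0\}$. So $\hat g$ is adapted at these points.

On $V$, property (b) shows that the added tensor involves only the $t_a$ belonging to faces of $R$ through $z$. It replaces the Euclidean metric in these variables by a Hessian metric. The other factors of \eqref{eq:adapted} are untouched. Hence $\hat g$ is a Hessian metric on $V$, and the faces of the other domains still split off. If $x\in V$ lies on faces of $R'$ with $i\geq3$, then $t_i(x)=0$ for these $i$, and the terms $dt_i^2$ split off by (b). If $x\in F'$, then $t_i(x)\leq0$ for all $i\geq3$. In that case (c) applies near $x$, and Lemma \ref{lem:plane} splits off $dt'^2$ as well. In each case the remaining factor is Hessian.
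\end{proof}

Note that $R'\subset R$, and that $R\setminus R'$ lies in any given neighbourhood of $F_1\cap F_2$ when $\eps$ is small. Also, near $F'$ the form $dt'$ is a non-negative combination of $dt_1$ and $dt_2$. For small $\eps$, the term $dt_i$ occurs only in any given neighbourhood of $F_i$.

\begin{theorem}\label{thm:exist}
If the real Pontryagin classes of $M$ vanish, then $M$ carries a Hessian metric.
\end{theorem}

\begin{proof}
Give $X=M\times\R^k$ a cubical structure by Theorem \ref{thm:cubical}. Choose $\B_1,\dots,\B_k$ and $\delta$ by Theorem \ref{thm:boxes}. Replace $X$ by a relatively compact open neighbourhood of the boxes.

For each $q$, alter the metric of $Q_q$ in a small disc about the vertex so that it becomes smooth and remains $O(2)$-invariant. Do this in the cone factors of a finite atlas. Near singular points the transition maps are products of elements of $O(2)$ and Euclidean isometries, up to permutation of the factors. So, if the discs are small enough, we obtain a well defined smooth metric on $X$. In each chart it is a product of surfaces and of $\R^m$. Every smooth metric on a surface is Hessian \cite{HW,Bryant}. By general position, our metric is therefore adapted to the family of all the boxes.

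Apply Proposition \ref{prop:merge} repeatedly, until each box has been replaced by a domain with a single face. Next we form unions. If $\{t_1\leq0\}$ and $\{t_2\leq0\}$ are two such domains, the metric is still adapted when we replace them by the one cornered domain $\{-t_1\leq0,\ -t_2\leq0\}$. Apply Proposition \ref{prop:merge} to this domain and reverse the sign of the new function. We obtain the domain $\{-\tau_\eps(-t_1,-t_2)\leq0\}$. It has a single face, it contains the union of the two domains, and it differs from the union only near the intersection of their boundaries. Continue until each family $\B_j$ has been merged into one compact smooth domain $\Omega_j$.

There are finitely many steps. By the remarks after Proposition \ref{prop:merge}, the following is true at each step, provided $\eps$ is chosen small enough: near any current face, the differential of its defining function is a non-negative combination of the $dt_a$ of nearby original faces from the same family. The domains also move as little as we please. So we can arrange that $\Omega_j$ is a $\delta$-rounding of $\B_j$.

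The final metric is adapted to $\Omega_1,\dots,\Omega_k$. At a point of $\partial\Omega_1\cap\dots\cap\partial\Omega_k$, this intersection is locally the second factor in \eqref{eq:adapted}. Its induced metric is therefore Hessian. By Theorem \ref{thm:boxes}, one of its components is diffeomorphic to $M$.
\end{proof}

\section{Hessian metrics are dense}\label{sec:dense}

The next result completes the proof of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:dense}
If $M$ carries a Hessian metric, then every Riemannian metric on $M$ is a uniform limit of Hessian metrics.
\end{theorem}

Inside a single Hessian chart we can change the metric by changing the potential. This cannot be done where one chart gives way to another, so we first deal with those places by a diffeomorphism. We write $g<g_0$ if $g_0-g$ is positive definite.

Two elementary facts will be used repeatedly. First, a local diffeomorphism of $\R^n$ which is the identity outside a compact set is a diffeomorphism. Second, suppose that $g$ is a metric on $\R^d$ and $\kappa\in C_c^\infty(\R^d)$. Then $\kappa^2g$ is a finite sum of \emph{primitive} terms $a^2d\ell^2$, with $a\in C_c^\infty(\R^d)$ and $\ell$ a non-zero linear function \cite{Nash}. Given a metric and such an $\ell$, we write $\xi=\nabla\ell/|\nabla\ell|^2$. Thus $d\ell(\xi)=1$, and the metric is the sum of $|\xi|^2d\ell^2$ and a form that annihilates $\xi$.

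\begin{proposition}\label{prop:skeleton}
Let $g<g_0$ be metrics on $M$, let $K$ be the $(n-1)$-skeleton of a smooth triangulation, and let $0<\eps<1$. There is a diffeomorphism $\varphi$ of $M$ such that $\varphi^*g<g_0$ everywhere, and $\varphi^*g>(1-\eps)g_0$ on $T_xM$ for every $x\in K$.
\end{proposition}

\begin{proof}
Let $S$ be an open simplex of dimension $d<n$. Identify $S$ with $\R^d$, and a tubular neighbourhood with $\R^d\times\R^{n-d}$. Choose the coordinates $(x,z)$ so that, along $S$, the $z$ directions are $g_0$-orthogonal to $S$. Write $g_S$ for the restriction of $g$ to $TS$. We describe two ways of replacing $g$ by a pullback while keeping $g<g_0$. Each is supported in an arbitrarily small neighbourhood of a compact subset of $S$.

\smallskip
\emph{Normal adjustment.} Let $g_1<g_0$ be an inner product on $TM|_S$ which agrees with $g$ on $TS$, and equals $g$ outside a compact subset of $S$. We can arrange that $\varphi^*g=g_1$ along $S$. This is a case of Gromov's local flexibility \cite{Gromov,BH}, and the proof is short.

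The Gram--Schmidt process gives a smooth family of linear automorphisms $A_s(x)$ of $T_xM$ which fix $T_xS$ and satisfy $A_s^*g=(1-s)g+sg_1$. It has $A_0=\id$, and $A_s=\id$ wherever $g_1=g$. Given $r>0$, a logarithmic cutoff gives a function $0\leq s(z)\leq1$ which is $1$ near $0$, vanishes for $|z|\geq r$, and satisfies $|z|\,|ds|\leq r$. Put
\[ \varphi(x,z)=(x,0)+A_{s(z)}(x)\,(0,z). \]
Then $d\varphi=A_{s(z)}(x)+O(r)$. For small $r$, therefore, $\varphi$ is a diffeomorphism with $\varphi^*g<g_0$. Along $S$ we have $\varphi^*g=g_1$.

\smallskip
\emph{Corrugation.} Let $a^2d\ell^2$ be a primitive term on $S$ with $g_S+a^2d\ell^2<g_0$ on $TS$. Suppose that $|a|/|\xi|$ is less than a small absolute constant. We can make the restriction of $\varphi^*g$ to $TS$ as close as we like to $g_S+a^2d\ell^2$.

Following Kuiper \cite{Kuiper}, for small $b$ choose smooth functions $\alpha(b,\theta)$ and $\beta(b,\theta)$, periodic in $\theta$ and zero for $b=0$, with
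\[ (1+\alpha_\theta)^2+\beta_\theta^2=1+b^2,\qquad 1+\alpha_\theta>0. \]
One can take $\beta=s\sin\theta$, where $s$ is determined by requiring $\sqrt{1+b^2-s^2\cos^2\theta}$ to have mean $1$. The implicit function theorem gives $s^2=2b^2+\cdots$ as a smooth function of $b^2$, so $s$ can be chosen smooth in $b$.

Let $\mu>0$ be small. By a normal adjustment, we may assume that $g=g_S+\mu^2|dz|^2$ at the points of $S$ near $\supp a$. Let $0\leq\chi(z)\leq1$ be supported in $|z|\leq r$, with $\chi(0)=1$. Evaluate $\alpha$ and $\beta$ at $b=a\chi/|\xi|$ and $\theta=\lambda\ell(x)$, and put
\[ \varphi(x,z)=\bigl(x+\lambda^{-1}\alpha\,\xi,\ z+(\lambda\mu)^{-1}|\xi|\,\beta\,e_1\bigr), \]
where $e_1$ is the first basis vector of $\R^{n-d}$. As $\lambda\to\infty$,
\[ d\varphi=\id+\bigl(\alpha_\theta\,\xi+\mu^{-1}|\xi|\,\beta_\theta\,e_1\bigr)\otimes d\ell+O(1/\lambda). \]
The leading term has determinant $1+\alpha_\theta>0$, so $\varphi$ is a diffeomorphism for large $\lambda$. On the set where $x\in\supp a$ and $|z|\leq r$, we find
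\[ \varphi^*g=g_S+a^2\chi^2d\ell^2+2\mu|\xi|\beta_\theta\,d\ell\,dz_1+\mu^2|dz|^2+E. \]
For fixed $\mu$, the error $E$ is as small as we like if we take $r$ small and then $\lambda$ large. For small $\mu$ the other terms add up to less than $g_0$, because the $z$ directions are $g_0$-orthogonal to $S$. Restricting to $TS$ gives the assertion.

\smallskip
Now treat the simplices of $K$ in order of increasing dimension. When we reach $S$, the inequality $g>(1-\eps)g_0$ holds along $S$ outside a compact set. Take $\kappa\in C_c^\infty(S)$ with $0\leq\kappa\leq1$ and $\kappa=1$ on that set. Along $S$ put
\[ \hat g=g+\kappa^2(1-\eps)(g_0-g), \]
so that $(1-\eps)g_0<\hat g<g_0$. Write the restriction of $\hat g-g$ to $TS$ as a sum of primitive terms, and divide each into many equal parts. Successive corrugations make $g_S$ as close as we like to the restriction of $\hat g$.

Let $g_1$ be $\hat g$ plus the remaining error on $TS$, extended by zero in the $z$ directions. Then $(1-\eps)g_0<g_1<g_0$, and a normal adjustment makes the metric equal to $g_1$ along $S$. If $d=0$, only this last step is needed. All the diffeomorphisms can be supported away from the simplices already treated.
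\end{proof}

\begin{lemma}\label{lem:shrink}
Let $h$ be a metric on $\R^n$ which is Hessian with respect to a flat torsion free connection $\nabla$, defined on all of $\R^n$. Let $a^2d\ell^2<h$ be a primitive term. Then $h-a^2d\ell^2$ is a uniform limit of metrics which equal $h$ outside $\supp a$, each of them Hessian with respect to some flat torsion free connection on $\R^n$.
\end{lemma}

\begin{proof}
Put $b=a/|\xi|$ and $s=b\sqrt{2-b^2}$. Then $|b|<1$ and $\sqrt{1-s^2}=1-b^2$. The map $\theta\mapsto\theta+s\sin\theta$ is a diffeomorphism of the circle, so we can define a smooth periodic function $u$ by
\[ 1+u(x,\theta+s\sin\theta)=\frac{1-b^2}{(1+s\cos\theta)^2}. \]
The mean of $1+u$ in its second argument is
\[ \frac1{2\pi}\int_0^{2\pi}\frac{1-b^2}{1+s\cos\theta}\,d\theta=\frac{1-b^2}{\sqrt{1-s^2}}=1. \]
So there is a unique periodic $U(x,\theta)$ of mean zero with $U_{\theta\theta}=|\xi|^2u$. It vanishes where $a=0$. The tensor
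\[ h_\lambda=h+\nabla d\bigl(\lambda^{-2}U(x,\lambda\ell)\bigr)=h+|\xi|^2u(x,\lambda\ell)\,d\ell^2+O(1/\lambda) \]
is positive definite for large $\lambda$, since $1+u>0$. It is Hessian with respect to $\nabla$.

Put $\varphi(x)=x+\lambda^{-1}s\sin(\lambda\ell)\,\xi$ and $\theta=\lambda\ell(x)$. Then $\lambda\ell\circ\varphi=\theta+s\sin\theta$ and $d\varphi=\id+s\cos\theta\,\xi\otimes d\ell+O(1/\lambda)$. So $\varphi$ is a diffeomorphism for large $\lambda$, and
\[ \varphi^*h_\lambda=h+|\xi|^2\bigl((1+u)(1+s\cos\theta)^2-1\bigr)d\ell^2+O(1/\lambda), \]
where $u$ is evaluated at $(x,\theta+s\sin\theta)$. The right hand side is $h-a^2d\ell^2+O(1/\lambda)$, and the left hand side is Hessian with respect to $\varphi^*\nabla$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $g$ be any metric and let $0<\eps<1$. Scale a Hessian metric $g_0$ so that $g<g_0$. Triangulate $M$ so finely that each simplex lies in a Hessian chart for $g_0$. Let $g'=\varphi^*g$ be given by Proposition \ref{prop:skeleton}.

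In each open $n$-simplex $\Delta$ we have $g'>(1-\eps)g_0$ outside a compact set. Choose $\kappa\in C_c^\infty(\Delta)$ with $0\leq\kappa\leq1$ and $\kappa=1$ on that set. Then
\[ g'\ \leq\ g_0-\kappa^2(g_0-g')\ \leq\ (1-\eps)^{-1}g'. \]
Identify $\Delta$ with $\R^n$ and write $\kappa^2(g_0-g')$ as a sum of primitive terms. Subtract them from $g_0$ one at a time, using Lemma \ref{lem:shrink}. We obtain a Hessian metric on $\Delta$ which equals $g_0$ near $\partial\Delta$ and is as close as we like to the middle term above.

These metrics fit together with $g_0$ to give a Hessian metric $h$ on $M$ with $(1-\eps)g'\leq h\leq(1-\eps)^{-2}g'$. The Hessian metric $(\varphi^{-1})^*h$ satisfies the same inequalities with $g$ in place of $g'$.
\end{proof}

Our methods leave three natural questions open.
\begin{enumerate}[(i)]
\item Which closed manifolds carry a real analytic Hessian metric? The constructions above depend on cutoff functions.
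\item When the Pontryagin classes vanish, are Hessian metrics dense in the $C^1$ topology?
\item Does every non-compact manifold with vanishing real Pontryagin classes carry a complete Hessian metric?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AA} S. Amari and J. Armstrong, Curvature of Hessian manifolds, \emph{Differential Geom. Appl.} 33 (2014), 1--12.
\bibitem{AN} S. Amari and H. Nagaoka, \emph{Methods of Information Geometry}, Amer. Math. Soc., 2000.
\bibitem{AT} N. Ay and W. Tuschmann, Dually flat manifolds and global information geometry, \emph{Open Syst. Inf. Dyn.} 9 (2002), 195--200.
\bibitem{BH} C. B\"ar and B. Hanke, Local flexibility for open partial differential relations, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{Becker} J. C. Becker, Characteristic classes and $K$-theory, in Lecture Notes in Math. 428, Springer, 1974.
\bibitem{BG} J. C. Becker and D. H. Gottlieb, The transfer map and fiber bundles, \emph{Topology} 14 (1975), 1--12.
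\bibitem{BHV} M. Boege, G. Hinojosa and A. Verjovsky, Any smooth knot $\mathbb{S}^n\hookrightarrow\R^{n+2}$ is isotopic to a cubic knot contained in the canonical scaffolding of $\R^{n+2}$, arXiv:0905.4053.
\bibitem{Bryant} R. L. Bryant, Hessianizability of surface metrics, arXiv:2405.06998.
\bibitem{CT} D. Cooper and W. P. Thurston, Triangulating $3$-manifolds using $5$ vertex link types, \emph{Topology} 27 (1988), 23--25.
\bibitem{Freedman} M. Freedman, Controlled Mather--Thurston theorems, arXiv:2006.00374.
\bibitem{Funar} L. Funar, Cubulations, immersions, mappability and a problem of Habegger, arXiv:math/9804046.
\bibitem{Gnandi} E. Gnandi, The topology of $3$-dimensional Hessian manifolds, arXiv:2510.21050.
\bibitem{Gromov} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.
\bibitem{Haefliger} A. Haefliger, Homotopy and integrability, in Lecture Notes in Math. 197, Springer, 1971, 133--163.
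\bibitem{HW} Q. Han and G. Wang, Hessian surfaces and local Lagrangian embeddings, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 675--685.
\bibitem{HV} J.-C. Hausmann and P. Vogel, The plus construction and lifting maps from high dimensional manifolds, in Proc. Sympos. Pure Math. 32, Amer. Math. Soc., 1978.
\bibitem{Kuiper} N. H. Kuiper, On $C^1$-isometric imbeddings I, II, \emph{Indag. Math.} 17 (1955), 545--556, 683--689.
\bibitem{Liu} H. Liu, On compact Hessian manifolds, arXiv:2509.01176.
\bibitem{MS} D. McDuff and G. Segal, Homology fibrations and the ``group-completion'' theorem, \emph{Invent. Math.} 31 (1976), 279--284.
\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.
\bibitem{NN} Y. Nesterov and A. Nemirovskii, \emph{Interior-Point Polynomial Algorithms in Convex Programming}, SIAM, 1994.
\bibitem{Novikov} S. P. Novikov, Topological invariance of rational classes of Pontrjagin, \emph{Dokl. Akad. Nauk SSSR} 163 (1965), 298--300.
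\bibitem{Richter} D. Richter, Generic orthotopes, preprint, 2022.
\bibitem{Segal73} G. Segal, The stable homotopy of complex projective space, \emph{Quart. J. Math.} 24 (1973), 1--5.
\bibitem{Segal74} G. Segal, Categories and cohomology theories, \emph{Topology} 13 (1974), 293--312.
\bibitem{Shima} H. Shima, \emph{The Geometry of Hessian Structures}, World Scientific, 2007.
\end{thebibliography}

\end{document}
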